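\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bx}{\operatorname{box}}

\begin{document}

\title[]{Congruence-Constrained Matching and Maximum Cut on Surfaces are Tractable for Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a symbolic Pfaffian or determinant in which every variable has bounded rank, and weights on the variables written in binary, we show how to find a monomial of minimum weight in randomized polynomial time. The monomial may also be required to satisfy a fixed number of linear congruences with fixed moduli, together with polynomial congruences of fixed degree modulo a fixed prime. The standard algebraic approach to such problems is only pseudo-polynomial.

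We obtain randomized strongly polynomial algorithms for minimum-weight perfect matchings, $T$-joins, and circulations whose labels have a prescribed sum in any fixed finite abelian group, and for maximum cut in graphs of bounded genus. As far as we know, no polynomial-time algorithm for maximum cut with arbitrary weights was known even on the torus; Galluccio, Loebl, and Vondr\'ak (\emph{Math.~Program.}~2001) solved the case of polynomially bounded weights.

The method treats the generating polynomial as a black box. Its values at the corners of any box of a suitable constant dimension satisfy one fixed equation. We prove that this equation predicts missing values without losing any precision. This allows the weights to be introduced one bit at a time while only polynomially many terms of a power series are stored.
\end{abstract}

\maketitle

\section{Introduction}

Given a graph with arbitrary edge weights, we show how to efficiently find a lightest perfect matching that satisfies a fixed system of congruences. Given a weighted graph on a fixed surface, we show how to efficiently find a maximum cut. Both results come from one theorem that removes the dependence on the size of the weights from a large class of algebraic algorithms.

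These algorithms encode the solutions to a problem as the monomials of a determinant or Pfaffian, which is then evaluated at a random point. The approach accommodates side constraints that are hard to handle combinatorially. For example, Bj\"orklund, Husfeldt, and Kaski~\cite{BHK} find a shortest even cycle in a directed graph by enumerating the cycle covers that are odd permutations. The parity of a permutation is that of its number of inversions, so this is a matching problem with one quadratic congruence (cf.~\cite{Chen}).

Weights are the weak point of the approach. One substitutes $t^{w_i}x_i$ for each variable $x_i$ and looks for the lowest power of $t$. The resulting polynomial has degree proportional to the weights, which is exponential in the length of the input. For plain matching, linear programming duality avoids this cost. Under a congruence, the optimum may lie far above the unconstrained optimum, and it appears only after exponentially many lighter terms have cancelled.

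Our main result is that the cost can nevertheless be avoided. A matrix is \emph{alternating} if it is skew-symmetric with zero diagonal. For $\mu\in\N^n$ we write $x^\mu=x_1^{\mu_1}\cdots x_n^{\mu_n}$.

\begin{Thm}[Minimum-weight monomial under congruences]\label{thm:main}
Fix a finite field $\F_0$, a finite abelian group $\Gamma$, and integers $r\geq1$ and $d\geq0$. The input consists of
\begin{itemize}
\item alternating matrices $A_0,A_1,\ldots,A_n$ over $\F_0$, all of the same even order, where $A_1,\ldots,A_n$ have rank at most $2r$;
\item labels $\ell_1,\ldots,\ell_n\in\Gamma$, a target $g\in\Gamma$, and an $n$-variate polynomial $P$ over $\F_0$ of degree at most $d$; and
\item weights $w\in\Q^n$.
\end{itemize}
Call $\mu\in\N^n$ \emph{feasible} if $x^\mu$ has a nonzero coefficient in $\Pf(A_0+\sum_i x_iA_i)$, and moreover $\sum_i\mu_i\ell_i=g$ and $P(\mu)\neq0$. There is a randomized strongly polynomial algorithm that, with probability at least $1-n^{-1}$, finds a feasible $\mu$ minimizing $w\cdot\mu$ or correctly reports that none exists.
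\end{Thm}

The theorem covers determinants whose coefficient matrices have rank at most $r$, because $\det M=\pm\Pf\bigl(\begin{smallmatrix}0&M\\-M^{\top}&0\end{smallmatrix}\bigr)$. Already the case $r=1$ gives algorithms for matchings, joins, and circulations under congruences (cf.~\S\ref{sect:matching}), and for maximum cut in graphs of bounded genus (cf.~\S\ref{sect:cut}). The last problem includes finding a ground state of a two-dimensional Ising spin glass with periodic boundary conditions, arbitrary couplings, and no external field.

Our algorithms are Monte Carlo, and we do not derandomize them. The exponent in the running time is a large constant that depends on $\Gamma$, $r$, and $d$. In particular, we do not obtain a polynomial bound when the modulus is part of the input, as it would have to be for minimum-weight exact matching.

\subsection{Overview of techniques}

Let $f$ be the generating polynomial of the feasible vectors, and let $\nu(w)$ be the optimum for integer weights $w$. We study the normalized polynomial
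\[
f_w=t^{-\nu(w)}f(t^{w_1}x_1,\ldots,t^{w_n}x_n).
\]
Modulo a small power of $t$, it enumerates the nearly optimal solutions. We have no small matrix that represents this truncation. Instead, we represent it by a \emph{table} of its values at the points of a random grid that differ from a base point in at most $k$ coordinates, where $k$ is a constant. Three facts make this sufficient.
\begin{itemize}
\item[(i)] \emph{Few parameters.} Let $k$ variables take two values each and fix the others. The resulting $2^k$ values of $f$ depend on only $k^{O(1)}$ parameters. For large enough $k$ they therefore satisfy a fixed homogeneous equation, which we call a \emph{box equation}. The same equation holds for every $f_w$.
\item[(ii)] \emph{Prediction without loss.} The box equation determines the values one step outside the table, to the full precision of the table.
\item[(iii)] \emph{Scaling.} By (ii), we can change one weight by one unit and lose only a constant number of digits, in renormalization. Doubling all weights is the substitution $t\mapsto t^2$, which doubles the number of known digits and so recovers the loss.
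\end{itemize}
The main technical point is (ii). The vector of values may lie at or very near a singular point of the equation, where Newton iteration loses precision. We avoid division altogether. We test each candidate digit by the order of vanishing of the equation on a ball around the vector.

\medskip\noindent
\emph{Remark.} Counting the parameters of restrictions is the lower-bound method of Nechiporuk~\cite{Nechiporuk} and Kalorkoti~\cite{Kalorkoti}; Hrube\v{s} and Joglekar~\cite{HJ} apply it to determinants in which each variable occurs a bounded number of times. Recovering a polynomial from an equation that it satisfies is familiar from the reconstruction arguments of Kabanets and Impagliazzo~\cite{KI} and of Guo, Kumar, Saptharishi, and Solomon~\cite{GKSS}. Scaling goes back to Edmonds and Karp~\cite{EK}, and Hirai and Ikeda~\cite{HI} combine it with truncated power series. What we add is the lossless prediction in (ii) and its use as a substitute for a dual solution.

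\subsection{Related work}

Table~\ref{tab} summarizes the closest earlier results.

\begin{table}[h]
\begin{tabular}{lll}\toprule
Problem & Weights & Reference\\\midrule
Perfect matching & binary & Edmonds~\cite{Edmonds}\\
Linear matroid parity & binary & Iwata and Kobayashi~\cite{IK}\\
Maximum cut, planar & binary & Hadlock~\cite{Hadlock}, Barahona~\cite{Barahona}\\
\addlinespace
Matching with parity constraints & unary & Geelen and Kapadia~\cite{GK}\\
Circulation with a congruence & unary & N\"agele, Santiago, and Zenklusen~\cite{NSZ}\\
Maximum cut, bounded genus & unary & Galluccio, Loebl, and Vondr\'ak~\cite{GLV}\\
Determinant, bounded-rank variables & unary & evaluation and interpolation\\
\addlinespace
Each of the last four & binary & This paper (randomized)\\\bottomrule
\end{tabular}
\vspace*{1mm}
\caption{Encodings of the weights for which polynomial time is achieved.}\label{tab}
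\end{table}

\noindent
\emph{Weighted determinants and Pfaffians.}
Randomized pseudo-polynomial algorithms go back to Lov\'asz~\cite{Lovasz}, Mulmuley, Vazirani, and Vazirani~\cite{MVV}, and Camerini, Galbiati, and Maffioli~\cite{CGM}. Iwata and Kobayashi~\cite{IK} point out that the Pfaffian formula does not immediately give even a randomized polynomial-time algorithm for weighted linear matroid parity. They solve that problem deterministically by a primal-dual method. Hirai and Ikeda~\cite{HI} handle binary weights for the \emph{noncommutative} determinant. This invariant has a duality theory, but in general it differs from the determinant studied here.

\medskip\noindent
\emph{Congruence constraints.}
Geelen and Kapadia~\cite{GK} use Pfaffians to treat matchings and $T$-joins with a fixed number of parity constraints. Schlotter and Seb\H{o}~\cite{SS} study the case of one constraint and conjecture that it has a deterministic polynomial-time algorithm; see also Seb\H{o}'s survey~\cite{Sebo}. Congruence-constrained circulations are a basic case of integer programming with bounded subdeterminants. Modulus two is settled by Artmann, Weismantel, and Zenklusen~\cite{AWZ}. For larger moduli, the algorithm of~\cite{NSZ} needs an objective encoded in unary.

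\medskip\noindent
\emph{Maximum cut.}
Galluccio, Loebl, and Vondr\'ak~\cite{GLV} compute the whole generating function of the cuts, which is why their weights must be small. Arbitrary weights can be handled for bounded crossing number~\cite{Chimani}, but toroidal graphs have unbounded crossing number. Recent work on toroidal instances~\cite{GF} uses the planar algorithm to obtain upper bounds.

\section{Preliminaries}

This section collects standard facts and defines the generating polynomial. All rings are commutative.

\subsection{Polynomials and weights}

For a nonzero polynomial $p$ in $t$ and possibly other indeterminates, $\ord p$ is the largest $j$ such that $t^j$ divides $p$. Unit vectors are written $\e_i$.

A nonzero polynomial of degree at most $\Delta$ vanishes at a uniformly random point over a finite field $\F$ with probability at most $\Delta/|\F|$~\cite{Schwartz,Zippel}. We also use the following rounding theorem.

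\begin{Thm}[Frank and Tardos~\cite{FT}]\label{thm:ft}
Given $w\in\Q^n$ and a positive integer $B$, one can find in strongly polynomial time a vector $\bar w\in\Z^n$ whose entries have $O(n^3+n^2\log B)$ bits, such that $w\cdot b$ and $\bar w\cdot b$ have the same sign for all $b\in\Z^n$ with $\|b\|_1<B$.
\end{Thm}

\subsection{Pfaffians}

Over any ring, the Pfaffian can be computed with polynomially many ring operations and no divisions~\cite{MSV}. It satisfies $\Pf(XAX^\top)=\det X\cdot\Pf A$. An alternating matrix of rank at most $2r$ over a field is a sum of $r$ matrices of the form $uv^\top-vu^\top$. The next lemma is the Pfaffian form of the matrix determinant lemma.

\begin{Lem}[Low-rank update]\label{lem:update}
For every $\lambda\geq1$ there is an integer polynomial $G(C,\tau)$, multilinear in $\tau=(\tau_1,\ldots,\tau_\lambda)$ and otherwise depending only on the entries above the diagonal of a $2\lambda\times2\lambda$ alternating matrix $C$, with the following property. Over any ring, for every invertible alternating matrix $B$ and every matrix $W$ with columns $u_1,v_1,\ldots,u_\lambda,v_\lambda$,
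\[
\Pf\Bigl(B+\sum_{j=1}^\lambda\tau_j(u_jv_j^\top-v_ju_j^\top)\Bigr)=\Pf(B)\,G(W^\top B^{-1}W,\tau).
\]
\end{Lem}
\begin{proof}
Treat the $\tau_j$ as invertible indeterminates. Let $Y$ be block diagonal with blocks $\bigl(\begin{smallmatrix}0&-1/\tau_j\\1/\tau_j&0\end{smallmatrix}\bigr)$. Then $WY^{-1}W^\top=\sum_j\tau_j(u_jv_j^\top-v_ju_j^\top)$. Eliminating either diagonal block gives
\[
\Pf(Y)\Pf(B+WY^{-1}W^\top)=\Pf\begin{pmatrix}B&W\\-W^\top&Y\end{pmatrix}=\Pf(B)\Pf(Y+W^\top B^{-1}W).
\]
Set $G(C,\tau)=\Pf(Y+C)/\Pf(Y)$. The numerator is multilinear in the $1/\tau_j$, and the denominator is $\prod_j(-1/\tau_j)$. Hence $G$ is a multilinear polynomial in $\tau$.
\end{proof}

Taking $B$ generic shows that the left-hand side is multilinear in $\tau$ for every alternating $B$. Thus the Pfaffian in Theorem~\ref{thm:main} has degree at most $r$ in each variable.

\subsection{Enumerating the feasible vectors}\label{sect:enum}

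Write $\Pf(A_0+\sum_ix_iA_i)=\sum_\mu c_\mu x^\mu$ and define
\begin{equation}\label{eq:f}
f=\sum_{\mu:\ \sum_i\mu_i\ell_i=g}P(\mu)\,c_\mu x^\mu\ \in\ \F_0[x_1,\ldots,x_n].
\end{equation}
The monomials of $f$ correspond exactly to the feasible vectors.

For a field $\K\supseteq\F_0$, let $\K[\Gamma]$ be the group algebra, with basis elements $[\gamma]$ for $\gamma\in\Gamma$. Put
\[
R_\K=\K[\Gamma][s_1,\ldots,s_n]/\langle s_1,\ldots,s_n\rangle^{d+1},\qquad \sigma_i=[\ell_i](1+s_i).
\]
Every power $\mu_i^j$ is an integer combination of $\binom{\mu_i}{0},\ldots,\binom{\mu_i}{j}$. So we can compute coefficients $P_\beta\in\F_0$ such that $P(\mu)=\sum_{|\beta|\leq d}P_\beta\prod_i\binom{\mu_i}{\beta_i}$ for all $\mu\in\N^n$. Let $\Lambda:R_\K\to\K$ be the $\K$-linear map that sends $[g]s^\beta$ to $P_\beta$ and sends $[\gamma]s^\beta$ to $0$ for $\gamma\neq g$. By the binomial theorem, $\Lambda(\sigma^\mu)$ equals $P(\mu)$ if $\sum_i\mu_i\ell_i=g$, and equals $0$ otherwise. Therefore
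\begin{equation}\label{eq:f-pf}
f(x)=\Lambda\Bigl(\Pf\Bigl(A_0+\sum_{i=1}^n x_i\sigma_iA_i\Bigr)\Bigr).
\end{equation}
The algebra $R_\K$ has dimension $|\Gamma|\binom{n+d}{d}$. Hence \eqref{eq:f-pf} evaluates $f$ over any finite extension of $\F_0$ in polynomial time.

\section{Box equations and prediction}

This section contains the main technical contribution. We show that $f$ satisfies a fixed equation on boxes, and that such an equation predicts values without loss of precision.

\subsection{Boxes}

For vectors $x,y$ of length $n$ and $S\subseteq[n]$, let $x[S\leftarrow y]$ be the vector that agrees with $y$ on $S$ and with $x$ elsewhere. For a polynomial $f$ and a set $K\subseteq[n]$ of size $k$, define
\[
\bx_K(f;x,y)=\bigl(f(x[S\leftarrow y])\bigr)_{S\subseteq K}.
\]
We identify $K$ with $[k]$ in increasing order. A \emph{box equation} for $f$, of dimension $k$, is a nonzero homogeneous polynomial $Q\in\F_0[z_S:S\subseteq[k]]$ such that
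\[
Q(\bx_K(f;x,y))=0\qquad\text{for all $K\subseteq[n]$ with $|K|=k$},
\]
identically in the indeterminates $x$ and $y$. For example, every product of univariate polynomials has the box equation $z_\emptyset z_{\{1,2\}}-z_{\{1\}}z_{\{2\}}$.

Call $Q$ \emph{symmetric} if, for every $T\subseteq[k]$, it is invariant under the substitution $z_S\mapsto z_{S\triangle T}$. The product of the $2^k$ images of $Q$ under these substitutions is a nonzero homogeneous multiple of $Q$, and it is symmetric. So we may always assume that a box equation is symmetric.

\subsection{A box equation for the generating polynomial}

\begin{Lem}[Existence of a box equation]\label{lem:box}
There are an integer $k$ and a polynomial $Q$, depending only on $\F_0$, $\Gamma$, $r$, and $d$, such that $Q$ is a box equation of dimension $k$ for every polynomial \eqref{eq:f}.
\end{Lem}
\begin{proof}
For an integer $k$, put
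\[
q=1+\binom{2rk}{2},\qquad \delta=|\Gamma|\,q+|\Gamma|\binom{q+d}{d}+2k.
\]
Since $\delta$ is polynomial in $k$, we can fix $k\geq1$ with $2^k>\delta$. We show that all boxes of dimension $k$ come from one parametrization with $\delta$ parameters.

Let $|K|=k$, let $\zeta$ be a new indeterminate, and let $\K=\F_0(x,y,\zeta)$. Let $J$ be an alternating matrix over $\F_0$ with determinant $1$. Write $f^\zeta$ for the polynomial \eqref{eq:f-pf} with $A_0$ replaced by $A_0+\zeta J$, and put
\[
B=A_0+\zeta J+\sum_{i\notin K}x_i\sigma_iA_i.
\]
The determinant of $B$ is a monic polynomial in $\zeta$. Multiplication by it is a $\K$-linear map on $R_\K$ whose own determinant is again monic in $\zeta$, and hence nonzero. So $B$ is invertible over $R_\K$.

For $i\in K$, write $\sigma_iA_i$ as a sum of $r$ matrices $uv^\top-vu^\top$ over $R_\K$. Lemma~\ref{lem:update} with $\lambda=rk$ gives, for all $X\in\K^K$,
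\[
\Pf\Bigl(B+\sum_{i\in K}X_i\sigma_iA_i\Bigr)=\Phi(\pi;X).
\]
Here $\pi\in R_\K^q$ lists $\Pf B$ and the entries of $W^\top B^{-1}W$ above the diagonal, and $\Phi$ is an integer polynomial that depends only on $r$ and $k$.

Split $\pi=\pi_0+\pi_1$, where $\pi_0\in\K[\Gamma]^q$ and the entries of $\pi_1$ lie in the ideal $\langle s_1,\ldots,s_n\rangle$. Any product of $d+1$ entries of $\pi_1$ is zero. Expanding in powers of $\pi_1$ thus gives
\[
\Phi(\pi;X)=\sum_{\alpha\in\N^q,\ |\alpha|\leq d}\Phi_\alpha(\pi_0;X)\,\pi_1^\alpha
\]
for integer polynomials $\Phi_\alpha$ determined by $\Phi$. Define $\K$-linear maps $\Lambda_\alpha:\K[\Gamma]\to\K$ by $\Lambda_\alpha(\rho)=\Lambda(\rho\,\pi_1^\alpha)$. Then
\[
f^\zeta(x[S\leftarrow y])=\sum_{|\alpha|\leq d}\Lambda_\alpha\bigl(\Phi_\alpha(\pi_0;X^S)\bigr)\qquad(S\subseteq K),
\]
where $X^S$ is the restriction of $x[S\leftarrow y]$ to $K$.

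The right-hand side is a polynomial $U_S$ over $\F_0$ in $\delta$ elements of $\K$: the $|\Gamma|q$ coordinates of $\pi_0$, the $|\Gamma|\binom{q+d}{d}$ values $\Lambda_\alpha([\gamma])$, and the $2k$ elements $x_i,y_i$ with $i\in K$. The polynomial $U_S$ depends neither on the input nor on $K$. Since $2^k>\delta$, the $2^k$ polynomials $U_S$ are annihilated by some nonzero polynomial over $\F_0$. Each $U_S$ is a linear form in the values $\Lambda_\alpha([\gamma])$, so every homogeneous component of the annihilator is also an annihilator. Let $Q$ be a nonzero such component.

Now $Q(\bx_K(f^\zeta;x,y))$ is a polynomial in $x,y,\zeta$ that is zero in $\K$. Setting $\zeta=0$ completes the proof.
\end{proof}

The polynomial $Q$ can be found once and for all by linear algebra, trying degrees $1,2,\ldots$ in turn.

\subsection{Every corner matters}

For the rest of this section, $f\in\F_0[x_1,\ldots,x_n]$ is any nonzero polynomial that has degree at most $r$ in each variable and a symmetric box equation $Q$ of dimension $k$ and degree $D$. Write $f=\sum_\mu f_\mu x^\mu$. For $w\in\Z^n$ define
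\begin{equation}\label{eq:fw}
\nu(w)=\min\{w\cdot\mu:f_\mu\neq0\},\qquad f_w=\sum_\mu f_\mu\,t^{\,w\cdot\mu-\nu(w)}x^\mu\ \in\ \F_0[t,x].
\end{equation}
Then $f_w\not\equiv0\pmod t$. Because $Q$ is homogeneous, substituting $t^{w_i}x_i$ for $x_i$ and $t^{w_i}y_i$ for $y_i$ shows that $Q(\bx_K(f_w;x,y))=0$.

For $|K|=k$ and an integer $j\geq1$, introduce indeterminates $h=(h_S)_{S\subseteq K}$ and put
\[
H(t,x,y,h)=Q\bigl(\bx_K(f_w;x,y)+t^jh\bigr).
\]
The part of $H$ of degree $D$ in $h$ is $t^{jD}Q(h)$, so $H\neq0$. Let $\psi=\ord H$, and let $\bar H(x,y,h)$ be the coefficient of $t^\psi$ in $H$.

\begin{Lem}[The far corner occurs]\label{lem:corner}
The polynomial $\bar H$ has positive degree in $h_K$.
\end{Lem}
\begin{proof}
The polynomial $\bar H$ is nonzero, and it vanishes at $h=0$ because $H$ does. Hence it has positive degree in some $h_{S_0}$. Put $T=S_0\triangle K$. Consider the substitution that exchanges $x_i$ with $y_i$ for all $i\in T$ and replaces each $h_S$ by $h_{S\triangle T}$. It permutes the coordinates of $\bx_K(f_w;x,y)+t^jh$ by $S\mapsto S\triangle T$. As $Q$ is symmetric, the substitution fixes $H$, and therefore $\bar H$. It takes $h_{S_0}$ to $h_K$.
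\end{proof}

Choose a monomial in $h$ that is divisible by $h_K$ and occurs in $\bar H$, and denote its coefficient by $\kappa_{w,K,j}(x,y)$. This is a nonzero polynomial of degree at most $Dnr$ in $x_1,\ldots,x_n$ and the $y_i$ with $i\in K$. The algorithm never computes it. We only need it to be nonzero at a random point.

\subsection{Predicting one digit}

Let $\F\supseteq\F_0$ be a field, let $a,b\in\F^n$, and let $i\notin K$. We move the box along the $i$th coordinate by an indeterminate amount $\epsilon$, and write
\begin{equation}\label{eq:z}
z=\bx_K(f_w;a+\epsilon\e_i,b)\ \in\ \F[t,\epsilon]^{2^k}.
\end{equation}
Suppose that we know the whole box at $\epsilon=0$, and that we know how all corners but the far one move. The next lemma recognizes how the far corner moves, one power of $t$ at a time.

\begin{Lem}[Digit test]\label{lem:digit}
Suppose that $\kappa_{w,K,j}(a,b)\neq0$. Let $\tilde z\in\F[t,\epsilon]^{2^k}$ satisfy
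\[
\tilde z=z+t^j\eta+t^{j-1}\lambda(\epsilon)\,\e_K,
\]
where $\eta\in\F[t,\epsilon]^{2^k}$ and $\lambda\in\F[\epsilon]$ with $\lambda(0)=0$. Then $\lambda=0$ if and only if
\begin{equation}\label{eq:test}
\ord Q(\tilde z+t^jh)=\ord Q(\tilde z|_{\epsilon=0}+t^jh).
\end{equation}
\end{Lem}
\begin{proof}
Since $t^\psi$ divides $H$, there is a polynomial $E$ with
\[
Q(z+t^jh)=H(t,a+\epsilon\e_i,b,h)=t^\psi E(t,\epsilon,h).
\]
Put $E_0(h)=E(0,0,h)=\bar H(a,b,h)$. By the assumption on $\kappa_{w,K,j}$, the polynomial $E_0$ has positive degree in $h_K$. We have
\[
Q(\tilde z+t^jh)=t^\psi E'(t,\epsilon,h),\qquad\text{where}\quad E'=E\bigl(t,\epsilon,h+\eta+t^{-1}\lambda(\epsilon)\e_K\bigr).
\]
Let $\eta_0=\eta(0,0)$. At $\epsilon=0$, the expression $E'$ is a polynomial whose value at $t=0$ is $E_0(h+\eta_0)\neq0$. So the right-hand side of \eqref{eq:test} equals $\psi$. The left-hand side cannot exceed the right-hand side. Thus \eqref{eq:test} holds if and only if $E'$ contains no negative power of $t$. This is certainly so when $\lambda=0$.

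Now suppose that $\lambda\neq0$, with lowest term $c\epsilon^m$, where $m\geq1$. Suppose for a contradiction that $E'$ is a polynomial. With new indeterminates $u$ and $v$, substitute $t=v^m$ and $\epsilon=uv$. This turns $t^{-1}\lambda(\epsilon)$ into a polynomial that is congruent to $cu^m$ modulo $v$. Setting $v=0$ in the definition of $E'$ gives
\[
E'(0,0,h)=E_0(h+\eta_0+cu^m\e_K).
\]
The left-hand side does not involve $u$. The right-hand side has degree $m\deg_{h_K}E_0>0$ in $u$, a contradiction.
\end{proof}

Observe that both sides of \eqref{eq:test} can be computed from $\tilde z$ alone.

\section{An efficient randomized algorithm for a minimum-weight monomial}

This section proves the following black-box theorem and deduces Theorem~\ref{thm:main} from it.

\begin{Thm}[Optimization from a box equation]\label{thm:blackbox}
Fix $\F_0$, $r$, $k$, and $Q$. Let $f\in\F_0[x_1,\ldots,x_n]$ have degree at most $r$ in each variable, and let $Q$ be a box equation for $f$ of dimension $k$. There is a randomized polynomial-time algorithm that, given $w\in\Z^n$ in binary, finds a monomial $x^\mu$ of $f$ minimizing $w\cdot\mu$ or reports that $f=0$. It is correct with probability at least $1-n^{-1}$. It accesses $f$ only through at most $(nr+1)^k$ evaluations over an extension field of polynomial size.
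\end{Thm}

We assume that $Q$ is symmetric of degree $D$, and we put $N=nr+1$. Until the algorithm is stated, we also assume that $f\neq0$.

\subsection{Tables}

A \emph{grid} is a family of elements $a_{i,j}$ of a finite field $\F\supseteq\F_0$, where $i\in[n]$ and $0\leq j\leq r$. A \emph{grid point} is a vector $b=(a_{1,j_1},\ldots,a_{n,j_n})$, and its \emph{support} is $\{i:j_i\neq0\}$. The \emph{base point} $a$ is the grid point with empty support. The \emph{table} for $w$ of \emph{precision} $M$ lists the values $f_w(b)\bmod t^M$ for all grid points $b$ whose support has size at most $k$. It has at most $N^k$ entries.

The grid is \emph{good} for $w$ if
\begin{itemize}
\item[(G1)] for each $i$, the elements $a_{i,0},\ldots,a_{i,r}$ are distinct;
\item[(G2)] $f_w(a)\not\equiv0\pmod t$; and
\item[(G3)] $\kappa_{w,K,j}(a,b)\neq0$ for all $1\leq j\leq2N$ and all grid points $b$ whose support $K$ has size $k$.
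\end{itemize}

\begin{Lem}[Extending a table along a line]\label{lem:line}
Suppose that the grid is good for $w$, and let $M\leq2N$. Let $b$ be a grid point whose support $K$ has size at most $k$, and let $i\notin K$. From the table for $w$ of precision $M$, we can compute $f_w(b+\epsilon\e_i)\bmod t^M$ in time polynomial in $n$ and $|\F|$.
\end{Lem}
\begin{proof}
The polynomial we seek has degree at most $r$ in $\epsilon$. If $|K|<k$, the table contains its values at $r+1$ distinct points, and we interpolate.

Let $|K|=k$, and let $z$ be as in \eqref{eq:z}. We seek $z_K$. For $S\neq K$, the previous case gives $\tilde z_S=z_S\bmod t^M$. Initialize $\tilde z_K$ to the table entry $f_w(b)\bmod t^M$. Then $\tilde z_K$ agrees with $z_K$ modulo $t^M$ at $\epsilon=0$, and our updates will preserve this.

For $j=1,\ldots,M$ in turn, suppose that $\tilde z_K\equiv z_K\pmod{t^{j-1}}$. There are $|\F|^r$ polynomials $\theta\in\F[\epsilon]$ of degree at most $r$ with $\theta(0)=0$. Exactly one of them satisfies $\tilde z_K+t^{j-1}\theta\equiv z_K\pmod{t^j}$. For every $\theta$, the vector $\tilde z+t^{j-1}\theta\e_K$ has the form required in Lemma~\ref{lem:digit}. By (G3), the correct $\theta$ is therefore the only one that passes the test \eqref{eq:test}. Find it by trying all candidates, and add $t^{j-1}\theta$ to $\tilde z_K$.

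Each test expands the fixed polynomial $Q$ at polynomials of degree $O(N)$ in a constant number of indeterminates. This takes polynomial time.
\end{proof}

\subsection{Changing the weights}

By \eqref{eq:fw}, we have
\begin{equation}\label{eq:double}
\nu(2w)=2\nu(w)\qquad\text{and}\qquad f_{2w}(t,x)=f_w(t^2,x).
\end{equation}
So a table for $w$ of precision $M$ gives a table for $2w$ of precision $2M$.

\begin{Lem}[Unit step]\label{lem:step}
Let $w'=w\pm\e_i$ and $r<M\leq2N$. Suppose that the grid is good for both $w$ and $w'$. From the table for $w$ of precision $M$, we can compute $\nu(w')-\nu(w)$ and the table for $w'$ of precision $M-r$, in time polynomial in $n$ and $|\F|$.
\end{Lem}
\begin{proof}
For each grid point $b$ in the table, let $p_b(X)$ be $f_w$ evaluated at $b$ with the $i$th coordinate replaced by an indeterminate $X$. We obtain $p_b\bmod t^M$ by applying Lemma~\ref{lem:line} to $b[\{i\}\leftarrow a]$ and substituting $\epsilon=X-a_{i,0}$. By \eqref{eq:fw},
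\begin{align*}
p_b(tb_i)&=t^\Delta f_{w'}(b),& \Delta&=\nu(w')-\nu(w),&&\text{if $w'=w+\e_i$};\\
t^rp_b(t^{-1}b_i)&=t^\Delta f_{w'}(b),& \Delta&=r+\nu(w')-\nu(w),&&\text{if $w'=w-\e_i$}.
\end{align*}
In both cases $0\leq\Delta\leq r$. Since $p_b$ has degree at most $r$, we know the left-hand side modulo $t^M$. By (G2) for $w'$, its order at $b=a$ is exactly $\Delta$, and we can read this off because $\Delta<M$. Dividing by $t^\Delta$ gives every $f_{w'}(b)$ modulo $t^{M-r}$.
\end{proof}

\subsection{The algorithm}

We now give the algorithm for Theorem~\ref{thm:blackbox}, with its analysis in brackets. If a step cannot be carried out as described, the algorithm stops and reports failure.

\begin{itemize}
\item[(S1)]
Replace each $w_i$ by $(r+1)^nw_i+(r+1)^{i-1}$.\\{}
[The new weight of $x^\mu$ is $(r+1)^n$ times its old weight, plus the number less than $(r+1)^n$ whose digits in base $r+1$ are $\mu_1,\ldots,\mu_n$. So the new minimizer is an old minimizer, and it can be read from $\nu(w)\bmod(r+1)^n$.]

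\item[(S2)]
Let $L$ be the bit length of $\max_i|w_i|$. For $l=0,\ldots,L$, define $w^{(l)}$ by
\[
w^{(l)}_i=\operatorname{sgn}(w_i)\bigl\lfloor|w_i|/2^{L-l}\bigr\rfloor.
\]
Then $w^{(0)}=0$, $w^{(L)}=w$, and $w^{(l)}-2w^{(l-1)}\in\{-1,0,1\}^n$. The \emph{route} is the sequence of weight vectors that passes from each $w^{(l-1)}$ to $w^{(l)}$ by one doubling followed by at most $n$ unit steps.\\{}
[The route has at most $\rho=1+L(n+1)$ vectors, and it depends only on $w$.]

\item[(S3)]
Put $Z=n(r+1)^2+\rho(1+2N^{k+1})$. Construct the smallest extension $\F$ of $\F_0$ with $|\F|\geq Dn^2rZ$. Draw all elements of the grid independently and uniformly from $\F$.\\{}
[Let $f\neq0$. The grid is good for every vector on the route provided that at most $Z$ fixed nonzero polynomials in the grid elements, each of degree at most $Dnr$, do not vanish. For (G3), note that $\kappa_{w,K,j}$ is evaluated at $n+k$ different members of the grid. By the union bound, the failure probability is at most $DnrZ/|\F|\leq n^{-1}$. We condition on success in what follows.]

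\item[(S4)]
Evaluate $f$ at all grid points whose support has size at most $k$. If $f(a)=0$, report that $f=0$ and stop.\\{}
[This is correct by (G2) for the zero weight vector, for which \eqref{eq:fw} is $f$ itself. Otherwise we have the table for $w^{(0)}$ of precision $N$, and $\nu(w^{(0)})=0$.]

\item[(S5)]
For $l=1,\ldots,L$, follow the route from $w^{(l-1)}$ to $w^{(l)}$. Use \eqref{eq:double} for the doubling and Lemma~\ref{lem:step} for the unit steps, and update $\nu$ along the way. Then truncate the table to precision $N$.\\{}
[Doubling raises the precision from $N$ to $2N$. The unit steps lower it by at most $nr$ in total, so it never drops below $N>r$.]

\item[(S6)]
Return the digits of $\nu(w)\bmod(r+1)^n$ in base $r+1$.
\end{itemize}

The field has size polynomial in $n$ and $L$, and there are at most $nL$ unit steps. The running time is thus polynomial. This completes the proof of Theorem~\ref{thm:blackbox}.

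To prove Theorem~\ref{thm:main}, first apply Theorem~\ref{thm:ft} with $B=nr+1$. This replaces the weights by integers with $O(n^3)$ bits and preserves all comparisons between exponent vectors. Then apply Theorem~\ref{thm:blackbox} to the polynomial \eqref{eq:f}. It has degree at most $r$ in each variable, it has a fixed box equation by Lemma~\ref{lem:box}, and it can be evaluated in polynomial time by \eqref{eq:f-pf}. \qed

\section{Matchings, joins, and circulations under congruences}\label{sect:matching}

This section applies Theorem~\ref{thm:main} with $r=1$. Throughout, $\Gamma$ is a fixed finite abelian group, weights are arbitrary rationals, and graphs may have parallel edges. The edges carry labels in $\Gamma$, and the \emph{label} of an edge set is the sum of the labels of its edges. Every algorithm is randomized and also detects infeasibility. Its error probability can be made exponentially small by repeating it and keeping the best output that is verified to be feasible.

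\begin{Thm}[Matching under congruences]\label{thm:matching}
Fix a prime $p$ and integers $c$ and $d$. Given a weighted and labeled graph, a target $g\in\Gamma$, and polynomials $P_1,\ldots,P_c$ over $\F_p$ of degree at most $d$ in the edge indicators, we can find in strongly polynomial time a lightest perfect matching that has label $g$ and satisfies $P_1=\cdots=P_c=0$.
\end{Thm}
\begin{proof}
Take $\F_0=\F_p$ and $A_0=0$. For each edge $uv$, take the matrix $\e_u\e_v^\top-\e_v\e_u^\top$. The monomials of the Pfaffian are the perfect matchings, with coefficients $\pm1$. Apply Theorem~\ref{thm:main} with $P=\prod_{j=1}^c(1-P_j^{p-1})$.
\end{proof}

No relation between $p$ and $|\Gamma|$ is required. The same proof applies to the parity bases of a matroid represented over $\F_p$, with the two vectors of each pair in place of $\e_u$ and $\e_v$~\cite{Lovasz}.

For a vertex set $T$, a \emph{$T$-join} is an edge set whose vertices of odd degree are exactly those in $T$. A loop contributes two to the degree.

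\begin{Thm}[Joins with a prescribed label]\label{thm:join}
Given a weighted and labeled graph, a vertex set $T$, and a target $g\in\Gamma$, we can find in strongly polynomial time a lightest $T$-join with label $g$.
\end{Thm}
\begin{proof}
We use a standard gadget in the style of Fisher~\cite{Fisher}. Replace each vertex $v$ by a clique with one vertex for every edge end at $v$. Add one more vertex to the clique if necessary, so that its size is odd exactly when $v\in T$. The clique edges have weight zero and label zero. Each original edge joins the two vertices that represent its ends, and it keeps its weight and label.

A set $J$ of original edges extends to a perfect matching by clique edges if and only if it leaves an even number of vertices uncovered in every clique. This holds if and only if $J$ is a $T$-join. Apply Theorem~\ref{thm:matching}.
\end{proof}

\begin{Thm}[Circulations with a prescribed label]\label{thm:circ}
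Given a weighted and labeled directed graph with integer lower and upper bounds on its arcs, and a target $g\in\Gamma$, we can find in strongly polynomial time a lightest integer circulation $x$ within the bounds such that $\sum_ex_e\ell_e=g$.
\end{Thm}
\begin{proof}
We use the usual proximity argument (cf.~\cite{NSZ}). Compute a lightest integer circulation $x^0$ within the bounds, ignoring the labels~\cite{Tardos}. For any solution $x$, write $x-x^0$ as a sum of signed cycle vectors, with repetitions allowed, that agree in sign with $x-x^0$. Adding any subsum to $x^0$ respects the bounds, so each cycle has nonnegative weight. If there are at least $|\Gamma|$ cycles, then two prefixes of the sum have the same label, and we can delete the cycles between them. Hence some optimal solution satisfies $\|x-x^0\|_\infty<|\Gamma|$.

Form the residual graph of $x^0$, in which a reversed arc has the negated weight and label. Replace a residual arc of capacity $u$ by $\min(u,|\Gamma|)$ parallel copies. It remains to find a lightest arc set that has label $g-\sum_ex^0_e\ell_e$ and is \emph{balanced}, meaning that in-degree equals out-degree at every vertex.

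Create two vertices $e'$ and $e''$ for each arc $e$, joined by an \emph{idle} edge of weight zero and label zero. Whenever the head of $e_1$ is the tail of $e_2$, add an edge $e_1'e_2''$ with the weight and label of $e_1$. An arc set is balanced if and only if it is the set of arcs whose idle edges are unused in some perfect matching. Weights and labels correspond, so Theorem~\ref{thm:matching} applies.
\end{proof}

\section{Maximum cut in graphs of bounded genus}\label{sect:cut}

A \emph{cut} is the set of edges between a vertex set and its complement. Either side may be empty.

\begin{Thm}[Maximum cut on a surface]\label{thm:cut}
For every fixed closed surface, orientable or not, there is a randomized strongly polynomial algorithm that finds a maximum-weight cut in any graph that is embeddable in the surface and has arbitrary rational edge weights.
\end{Thm}
\begin{proof}
We may treat the components separately, so let $G=(V,E)$ be connected with at least one edge. Find a cellular embedding of $G$ in a surface whose Euler genus $\gamma$ is at most that of the fixed surface. This takes linear time by Mohar's algorithm~\cite{Mohar}. Let $\mathcal F$ be the set of faces, so that $|V|-|E|+|\mathcal F|=2-\gamma$, and let $G^*$ be the dual graph. We identify the edges of $G^*$ with those of $G$.

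Work in $\F_2^E$. The cycle space of $G$ has dimension $|E|-|V|+1$. It contains the face boundaries, which are the rows of the incidence matrix of the connected graph $G^*$. These span a subspace of dimension $|\mathcal F|-1$. By Gaussian elimination, we find $\gamma$ further elements $Z_1,\ldots,Z_\gamma$ of the cycle space that span it together with the face boundaries. Give each edge $e$ the label $\ell_e\in\Z_2^\gamma$ whose $j$th coordinate is $1$ exactly when $e\in Z_j$.

An edge set $J$ is a cut of $G$ if and only if it is orthogonal to the cycle space. It is orthogonal to all face boundaries if and only if it is an $\emptyset$-join of $G^*$. It is orthogonal to $Z_1,\ldots,Z_\gamma$ if and only if its label is zero. Thus the cuts of $G$ are exactly the $\emptyset$-joins of $G^*$ with label zero. Negate the weights and apply Theorem~\ref{thm:join} with $\Gamma=\Z_2^\gamma$.
\end{proof}

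For spins $\varsigma\in\{-1,1\}^V$ and couplings $J_{uv}$, the Ising energy $-\sum_{uv\in E}J_{uv}\varsigma_u\varsigma_v$ equals a constant plus twice the total coupling across the cut defined by $\varsigma$. Theorem~\ref{thm:cut}, with weights $-J_{uv}$, therefore finds an exact ground state on any fixed surface.

\end{document}
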